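\documentclass[a4paper,10pt]{amsart}
\usepackage{enumerate}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Err}{\mathcal{E}}
\newcommand{\Norm}{\mathfrak{N}}
\newcommand{\ia}{\mathfrak{a}}
\newcommand{\ib}{\mathfrak{b}}
\newcommand{\ip}{\mathfrak{p}}
\newcommand{\va}{\mathbf{a}}
\newcommand{\vx}{\mathbf{x}}
\newcommand{\vd}{\mathbf{d}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Vol}{Vol}
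\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}

\title[Manin's conjecture for symmetric powers]{Manin's conjecture for symmetric powers of projective space in an exponential range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be a number field of degree $d$, and let $n\geq 3$. Manin's conjecture for $\Sym^e\IP^n$ predicts that $\IP^n$ contains asymptotically $cX^{de(n+1)}$ points of degree $e$ over $k$ and height at most $X$, once the accumulating points have been removed. Formulae of this shape were known for $e<n$. We prove such a formula, with error term $O(X^{de(n+1)-1})$, for all $e$ up to $2^{(1/4+o(1))n}$.

We also give explicit exceptional sets. For instance, it suffices to remove the points on $k$-rational hyperplanes if $10\sqrt e+1\leq n<e$, and this threshold is sharp up to a constant factor.

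The main tool is an upper bound, valid in every degree and dimension, for the number of algebraic points of bounded height whose conjugates have a large Seshadri constant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $k\subset\Qbar\subset\IC$ be a number field of degree $d$, and let $H(\cdot)$ be the absolute multiplicative Weil height on $\IP^n(\Qbar)$. For a set $\cA$ of algebraic points we denote by $N(\cA,X)$ the number of $P\in\cA$ with $H(P)\leq X$. If $K$ is an extension of $k$ of degree $e\geq 2$, then Schanuel's theorem \cite{Schanuel} states that
\begin{equation*}
N(\IP^n(K),X)=S_K(n)X^{de(n+1)}+O_{K,n}(X^{de(n+1)-1}),
\end{equation*}
with the constant $S_K(n)$ recalled in (\ref{Schanuelconstant}) below.

In this article the degree $e$ is fixed but the field $K$ varies. Write $\IP^n(k;e)$ for the set of points $P$ with $[k(P):k]=e$. Adding up Schanuel's main terms leads to the series
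\begin{equation*}
S(k,e,n):=\sum_{[K:k]=e}S_K(n),
\end{equation*}
taken over all extensions $K\subset\Qbar$ of degree $e$. One is thus led to ask for which subsets $\cS\subseteq\IP^n(k;e)$ we have
\begin{equation}\label{formula}
N(\cS,X)=S(k,e,n)X^{de(n+1)}+O(X^{de(n+1)-1}).
\end{equation}
The convergence of the series is always understood to be part of this assertion.

For the full set $\cS=\IP^n(k;e)$ the main term in (\ref{formula}) was established by Schmidt \cite{Schmidt2} when $k=\Q$, $e=2$ and $n\geq 3$, by Gao \cite{Gao} when $k=\Q$ and $n>e$, and by Widmer \cite{Widmer2} for arbitrary $k$ when $n>5e/2+4+2/(de)$. Guignard \cite{Guignard} extended these results further. None of them can reach the range $n<e$. Indeed, as observed by Schmidt \cite{Schmidt1}, a single $k$-rational line already carries $\gg X^{de(e+1)}$ points of degree $e$; the precise asymptotics on a line are due to Masser and Vaaler \cite{MV}.

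Manin's conjecture \cite{BM}, \cite{BT} attributes this failure to accumulating subvarieties. The set $Z(P)$ of conjugates of $P\in\IP^n(k;e)$ over $k$ is a $k$-rational point of the symmetric power $\Sym^e\IP^n$. For $n\geq 3$ this is a Fano variety of Picard number one with terminal singularities, and $H(P)^{de(n+1)}$ is an anticanonical height of $Z(P)$. Collinear configurations lie in a proper closed subset if $e\geq 3$. This point of view was developed by Le Rudulier \cite{LeRudulier}. Ellenberg, Satriano and Zureick-Brown \cite[Section 4]{ESZB} spell out the resulting prediction: on a suitable dense open subset of $\Sym^e\IP^n$ the growth exponent should be $de(n+1)$, however large $e$ is. In support of this they cite Guignard's upper bound, sharp up to $X^\varepsilon$, for the non-collinear cubic points of the plane. To our knowledge, no formula of the shape (\ref{formula}) has been proved for any pair with $n\leq e$.

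Our first theorem confirms the prediction for degrees that are exponentially large in the dimension. For an open subset $U$ of $\Sym^e\IP^n$ let $\IP^n(k;e)_U$ be the set of $P\in\IP^n(k;e)$ with $Z(P)\in U$.

\begin{theorem}\label{ThmManin}
Let $e\geq 2$, put $r=\lceil\log_2e\rceil$, and suppose that
\begin{equation*}
n>4r+4\log r+5.
\end{equation*}
Then there is a dense open subset $U$ of $\Sym^e\IP^n$, defined over $\Q$, such that for every number field $k$ of degree $d$ the series $S(k,e,n)$ converges and, for $X\geq 1$,
\begin{equation*}
N(\IP^n(k;e)_U,X)=S(k,e,n)X^{de(n+1)}+O(X^{de(n+1)-1}).
\end{equation*}
The same holds for every dense open subset of $U$. The implied constant depends on $k$, $e$, $n$ and the open set.
\end{theorem}

In $\IP^{100}$, for example, the theorem covers every degree up to $2^{20}$. The $k$-points of $\Sym^e\IP^n$ that are not of the form $Z(P)$ come from the covers $\Sym^i\IP^n\times\Sym^{e-i}\IP^n$, and so form a thin set. Thus, outside a thin set, $\Sym^e\IP^n$ has $e^{-1}S(k,e,n)B+O(B^{1-1/(de(n+1))})$ rational points of anticanonical height at most $B$. This is what we mean by Manin's conjecture here; we do not discuss a Tamagawa interpretation of the constant.

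The conjecture remains open when $n$ is small compared with $\log e$, and there is a concrete obstacle. By the Brauer--Siegel theorem, the convergence of $S(k,e,n)$ implies that $k$ has $O(Y^{n/2+\varepsilon})$ extensions of degree $e$ with discriminant at most $Y$ in absolute value. A range $n=o(\log e)$ would therefore require a bound for the number of fields with exponent $o(\log e)$. The bound of Lemke Oliver and Thorne \cite{LOT} has exponent $O((\log e)^2)$, so it does not even give the convergence asserted in Theorem \ref{ThmManin}. Our proof uses no bound of this kind.

Next we ask which points have to be removed. For a finite non-empty set $Z\subset\IP^n(\IC)$ we put
\begin{equation}\label{deftau}
\tau(Z):=\sup_\Gamma\frac{\sum_{z\in Z}\mult_z\Gamma}{\deg\Gamma},
\end{equation}
where $\Gamma$ runs over the irreducible curves in $\IP^n$. So $1/\tau(Z)$ is the Seshadri constant of $\OO(1)$ along $Z$. A set of $e$ collinear points has $\tau(Z)=e$, whereas a general set of at most $2^n$ points has $\tau(Z)<3$. The next result says that all accumulation is caused by curves of low degree through many conjugates.

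\begin{theorem}\label{Thmcurves}
Let $e\geq 2$, let $\tau>2$, and suppose that $n\geq 6\tau\lceil\log e/\log\tau\rceil$. Then (\ref{formula}) holds for
\begin{equation*}
\cS=\{P\in\IP^n(k;e):\tau(Z(P))\leq\tau\}.
\end{equation*}
The implied constant depends on $k$, $e$, $n$ and $\tau$.
\end{theorem}

In view of Schmidt's observation, the first thing one would try is to discard just the points on proper $k$-rational linear subspaces. We determine, up to a constant factor, when this is enough.

\begin{theorem}\label{Thmlinear}
Let $1\leq n<e$, and let $\cS$ be the set of points in $\IP^n(k;e)$ that lie on no hyperplane defined over $k$. If $n\geq 10\sqrt e+1$ then (\ref{formula}) holds, with an implied constant depending on $k$, $e$ and $n$. If $n(n+1)\leq e$ then $N(\cS,X)/X^{de(n+1)}$ tends to infinity with $X$.
\end{theorem}

All three theorems rest on the following upper bound, in which degree and dimension are unrestricted. For a positive integer $r$ we set
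\begin{equation*}
\kappa(r):=r+\sum_{j=1}^r\frac1j.
\end{equation*}

\begin{theorem}\label{Thmupper}
Let $r\geq 1$, $e\geq 2$, $\tau\geq 1$ and $\varepsilon>0$. For $X\geq 1$, the number of $P\in\IP^r(k;e)$ with $\tau(Z(P))\leq\tau$ and $H(P)\leq X$ is
\begin{equation*}
O(X^{de\tau\kappa(r)+\varepsilon}).
\end{equation*}
The implied constant depends on $k$, $e$, $r$, $\tau$ and $\varepsilon$.
\end{theorem}

For each $\tau>\lceil e^{1/r}\rceil$ the condition on $Z(P)$ holds on a dense open subset of $\Sym^e\IP^r$ (Lemmata \ref{examples} and \ref{open}). For fixed $r$ the exponent on this subset is therefore $O(de^{1+1/r})$, compared with $de(e+1)$ on a line.

We prove Theorem \ref{Thmupper} by the determinant method of Bombieri and Pila \cite{BP}, in the $p$-adic form due to Heath-Brown \cite{HB}; see Broberg \cite{Broberg} for number fields, and Salberger \cite{Salberger} for singular reductions and the simultaneous use of several primes. Our points lie in varying fields, and we sort them by the reduction of their whole Galois orbit. That Seshadri constants govern how closely points of bounded height can cluster is familiar from the work of McKinnon and Roth \cite{MR}.

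To pass from Theorem \ref{Thmupper} to asymptotics we order the fields by the height of a small generating point and sum a uniform version of Schanuel's theorem. This is the strategy of Widmer \cite{Widmer1}, \cite{Widmer2}. Our generating points are general points of a space whose dimension is about $\log e$. The idea of recording a field by a general tuple of small elements is that of Ellenberg and Venkatesh \cite{EV}, and tuples of logarithmic length appear in \cite{Couveignes} and \cite{LOT}.

The article is organized in the following way. Section \ref{secSeshadri} collects basic facts about $\tau(Z)$, and in Section \ref{secprojection} we control $\tau(Z)$ under generic projections, which is needed for Theorems \ref{Thmcurves} and \ref{Thmlinear} only. Theorem \ref{Thmupper} is proved in Section \ref{secupper}. After some preliminaries on ideal lattices in Section \ref{seclattices}, we prove the uniform version of Schanuel's theorem in Section \ref{secSchanuel}. Section \ref{secgeneral} contains our general counting result, Theorem \ref{generalthm}, whose proof occupies Section \ref{secproofgeneral}. Theorems \ref{ThmManin}, \ref{Thmcurves} and \ref{Thmlinear} are derived from it in Section \ref{secdeduce}.

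We write $\Norm$ for the absolute norm of ideals. The absolute values $|\cdot|_w$ on a number field extend the usual ones on $\Q$, and $d_w$ is the local degree. For a vector, $|\cdot|_w$ denotes the maximum over the coordinates. We often use the Schwartz--Zippel lemma: a nonzero complex polynomial of degree at most $b$ vanishes on a proportion of at most $b/\min_i|I_i|$ of a finite product set $\prod_iI_i$. In particular, it is nonzero at some point with coordinates in $\{0,\ldots,b\}$.

\section{Preliminaries on Seshadri constants}\label{secSeshadri}
In this section and the next we work over $\IC$. Let $Z\subset\IP^r$ be finite and non-empty, and let $\nu:C\to\IP^r$ be a non-constant morphism from a smooth connected projective curve. We write $\nu^*Z$ for the scheme-theoretic preimage of $Z$, an effective divisor on $C$. With $\Gamma=\nu(C)$ we have
\begin{equation}\label{ratio}
\frac{\deg\nu^*Z}{\deg\nu^*\OO(1)}=\frac{\sum_{z\in Z}\mult_z\Gamma}{\deg\Gamma}.
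\end{equation}
We call this number the \emph{ratio} of $\nu$, or of $\Gamma$, with respect to $Z$.

\begin{lemma}\label{Bezout}
A form of degree $m$ that vanishes to order at least $t$ at each point of $Z$ vanishes on every irreducible curve of ratio larger than $m/t$. In particular, if these forms have only finitely many common zeros then $\tau(Z)\leq m/t$.
\end{lemma}
\begin{proof}
If the form does not vanish on $\nu(C)$ then its pull-back has a divisor of degree $m\deg\nu^*\OO(1)$, and this divisor is at least $t\nu^*Z$.
\end{proof}

\begin{lemma}\label{examples}\
\begin{enumerate}[(i)]
\item If $b$ is a positive integer and $e\leq b^r$, then there is a set $Z$ of $e$ points in $\IP^r$ with $\tau(Z)\leq b$.
\item If $P\in\IP^n(k;e)$ lies on no hyperplane defined over $k$, then $\tau(Z(P))\leq 2e/(n+1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{(i)}: The forms $\prod_{j=0}^{b-1}(y_i-jy_0)$, $1\leq i\leq r$, have exactly $b^r$ common zeros. Take $e$ of them and apply Lemma \ref{Bezout}.

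\emph{(ii)}: The linear span of $Z(P)$ is defined over $k$, so $Z(P)$ contains a set $B$ of $n+1$ linearly independent points. In suitable coordinates $B$ is the common zero set of the quadrics $y_iy_j$, $i<j$. Hence $\sum_{z\in B}\mult_z\Gamma\leq 2\deg\Gamma$ for every irreducible curve $\Gamma$. The same is true for each Galois conjugate of $B$, and these conjugates cover all points of $Z(P)$ equally often. Averaging over them gives the claim.
\end{proof}

Let $\Omega_r(\tau)\subset(\IP^r)^e$ be the set of $e$-tuples of distinct points whose underlying set $Z$ satisfies $\tau(Z)<\tau$.

\begin{lemma}\label{open}
Let $\tau>1$ be rational. Then $\Omega_r(\tau)$ is Zariski open and defined over $\Q$. Moreover, there are positive integers $m$ and $t$ with $m/t=\tau$, depending only on $r$, $e$ and $\tau$, such that for each $Z$ in $\Omega_r(\tau)$ the forms of degree $m$ vanishing to order at least $t$ on $Z$ have no common zero outside $Z$.
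\end{lemma}
\begin{proof}
On the blow-up of $\IP^r$ along $Z$, let $L$ be the pull-back of the hyperplane class and $E$ the sum of the exceptional divisors. By (\ref{deftau}) the class $aL-E$ is nef if and only if $a\geq\tau(Z)$, and it is ample for large $a$. Since the ample cone is the interior of the nef cone, $\tau L-E$ is ample if and only if $\tau>\tau(Z)$.

The blow-ups form a smooth projective family over the variety of tuples of distinct points. The locus where a line bundle is ample on the fibre is open, and over this locus the bundle is relatively ample \cite[Theorems 1.2.17 and 1.7.8]{Laz}. Thus $\Omega_r(\tau)$ is open, and it is defined over $\Q$ because it is stable under $\Aut(\IC)$. As it is Noetherian, a single multiple $mL-tE$ of $\tau L-E$ is very ample on all fibres above it. The sections of $mL-tE$ are the forms in question.
\end{proof}

\section{Generic projections}\label{secprojection}
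We call a tuple $x=(x_0,\ldots,x_j)$ of complex linear forms on $\IP^n$, with $1\leq j\leq n$, \emph{generic} if its coefficients are algebraically independent over $\Qbar$. Fix a set $Z\subset\IP^n(\Qbar)$ of $e$ points. A generic tuple maps $Z$ bijectively onto a subset $Z_x$ of $\IP^j$. The aim of this section is the following bound.

\begin{proposition}\label{projection}
Let $r\geq 1$ and $2r-1\leq n$. For generic $x=(x_0,\ldots,x_{2r-1})$ we have
\begin{equation*}
\tau(Z_x)\leq\max\{\tau(Z),e^{1/r}\}.
\end{equation*}
\end{proposition}

Fix $\tau>\max\{\tau(Z),e^{1/r}\}$. For a generic tuple $x$ of length $j+1$, call an irreducible curve in $\IP^j$ \emph{bad} if its ratio with respect to $Z_x$ exceeds $\tau$. Let $Y_x$ be the Zariski closure of the union of the bad curves. Then
\begin{equation}\label{equivariance}
Y_{\phi x}=\phi Y_x\quad(\phi\in\Aut(\IC/\Qbar)),\qquad Y_{gx}=gY_x\quad(g\in\GL_{j+1}(\Q)).
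\end{equation}
The group $\Aut(\IC/\Qbar)$ is transitive on generic tuples of a given length, so $s_j:=\dim Y_x$ depends only on $j$. Either $Y_x$ is empty, in which case we put $s_j=-\infty$, or $s_j\geq 1$.

If $j\geq r$ then $\tau^j>e$. For large $t$ and $m=\lfloor\tau t\rfloor$ we then have $\binom{m+j}{j}>e\binom{t-1+j}{j}$, so a nonzero form of degree $m$ vanishes to order at least $t$ on $Z_x$. Lemma \ref{Bezout} gives
\begin{equation}\label{proper}
s_j\leq j-1\qquad(r\leq j\leq n).
\end{equation}

Now let $r\leq j<n$. Let $y_0,\ldots,y_{j+1}$ be the coordinates on $\IP^{j+1}$, and let $p$ be the projection to $\IP^j$ with centre $c=(0:\cdots:0:1)$.

\begin{lemma}\label{onestep}
Let $x=(x',x_{j+1})$ be generic of length $j+2$.
\begin{enumerate}[(i)]
\item We have $c\notin Y_x$ and $p(Y_x)\subseteq Y_{x'}$. In particular, $p$ is finite on $Y_x$, and $s_{j+1}\leq s_j$.
\item Let $z\in Z$ and put $\ell_i=y_i-(x_i(z)/x_0(z))y_0$. If $\nu:C\to Y_x$ is a non-constant morphism from a smooth connected projective curve, then at every point of $C$
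\begin{equation*}
\ord\nu^*\ell_{j+1}\geq\min_{1\leq i\leq j}\ord\nu^*\ell_i.
\end{equation*}
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that a proper closed subset $T_x\subset\IP^{j+1}$ is attached to each generic $x$, subject to the rules (\ref{equivariance}). Then $c\notin T_x$. Otherwise the first rule would give $c\in T_x$ for all generic $x$. The second would then give $g^{-1}c\in T_x$ for all $g\in\GL_{j+2}(\Q)$, and these points are dense.

\emph{(i)}: By (\ref{proper}) we may take $T_x=Y_x$, so $c\notin Y_x$. If $\nu$ is the normalization of a bad curve then $p\nu$ has the same degree as $\nu$, and $(p\nu)^*Z_{x'}\geq\nu^*Z_x$. By (\ref{ratio}) the projection maps bad curves to bad curves.

\emph{(ii)}: The map $q=(\ell_1:\cdots:\ell_{j+1})$ is the projection from $x(z)$. Let $Y'$ be the closure of $q(Y_x\setminus\{x(z)\})$, and let $T_x=\{x(z)\}\cup q^{-1}(Y')$ be the cone over $Y_x$ with vertex $x(z)$. By \emph{(i)} and (\ref{proper}) its dimension is at most $j$. Hence $c\notin T_x$, which means that $(0:\cdots:0:1)\notin Y'$. The map $q\nu$ extends to a morphism $C\to Y'$. It therefore never takes the value $(0:\cdots:0:1)$, and this is the assertion.
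\end{proof}

\begin{lemma}\label{drop}
If $r\leq j<n$ and $s_{j+1}\geq 1$, then $s_{j+1}<s_j$.
\end{lemma}
\begin{proof}
Assume that $s_{j+1}=s_j\geq 1$. Choose a generic tuple $(x_0,\ldots,x_n)$, use it as a coordinate system on $\IP^n$, and put $x'=(x_0,\ldots,x_j)$. By Lemma \ref{onestep}, \emph{(i)}, the set $p(Y_{(x',x_{j+1})})$ contains an irreducible component $W$ of $Y_{x'}$.

Let $F\subset\IC$ be the algebraic closure of the field generated by the coefficients of $x'$. By (\ref{equivariance}) the set $Y_{x'}$ is defined over $F$, and hence so is $W$. For each $i>j$ some element of $\Aut(\IC/F)$ sends $x_{j+1}$ to $x_i$. Consequently
\begin{equation*}
W\subseteq p(Y_{(x',x_i)})\qquad(j<i\leq n).
\end{equation*}

The bad curves are dense in $Y_{x'}$, so one of them, say $\Gamma$, lies in $W$. For each $i>j$ choose an irreducible curve $\Gamma_i\subseteq Y_{(x',x_i)}$ with $p(\Gamma_i)=\Gamma$. A compositum of the function fields $\IC(\Gamma_i)$ over $\IC(\Gamma)$ yields a smooth connected projective curve $C$ and surjections $\nu:C\to\Gamma$ and $\nu_i:C\to\Gamma_i$ with $p\nu_i=\nu$. Write $\nu=(f_0:\cdots:f_j)$ with sections of $\nu^*\OO(1)$ that have no common zero. Since $c\notin\Gamma_i$, we have $\nu_i=(f_0:\cdots:f_j:f_i)$ with a further global section $f_i$ of the same bundle.

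The morphism $\psi=(f_0:\cdots:f_n):C\to\IP^n$ has the same degree as $\nu$. Lemma \ref{onestep}, \emph{(ii)}, applied to each $\nu_i$ and each $z\in Z$, shows that $\psi^*Z=\nu^*Z_{x'}$. So the ratio of $\psi$ with respect to $Z$ exceeds $\tau$. This contradicts $\tau>\tau(Z)$.
\end{proof}

If $s_{2r-1}\geq 1$ then $r-1$ applications of Lemma \ref{drop} give $s_r\geq r$, contrary to (\ref{proper}). So there is no bad curve in $\IP^{2r-1}$. As $\tau>\max\{\tau(Z),e^{1/r}\}$ was arbitrary, Proposition \ref{projection} follows.

\section{Proof of Theorem \ref{Thmupper}}\label{secupper}
Implied constants in this section may depend on $k$, $e$, $r$, $\tau$ and $\varepsilon$. By Northcott's theorem we may assume that $X$ is large. Let $\cP$ be the finite set of points to be counted. Applying Lemma \ref{open} to a rational number in $(\tau,\tau+\varepsilon]$, we fix $m$ and $t$ with
\begin{equation}\label{mt}
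m/t\leq\tau+\varepsilon
\end{equation}
such that, for every $P\in\cP$, the forms of degree $m$ vanishing to order at least $t$ on $Z(P)$ have only finitely many common zeros.

We call a prime ideal $\ip$ of $\OO_k$ \emph{good} for $P$ if it is unramified in $k(P)$, and if there are $r$ such forms $F_1,\ldots,F_r$ with coefficients in $\OO_k$ whose reductions have only finitely many common zeros in $\IP^r(\overline{\IF}_\ip)$. Here $\IF_\ip=\OO_k/\ip$.

\begin{lemma}\label{goodprimes}
For each $P\in\cP$ there is a nonzero $\beta\in\OO_k$ of norm at most $X^{O(1)}$ such that every prime ideal not dividing $\beta$ is good for $P$.
\end{lemma}
\begin{proof}
Call an algebraic integer small if all its conjugates have absolute value at most $X^{O(1)}$. Put $K=k(P)$. Normalize one coordinate of $P$ to be $1$ and multiply by the norm of the denominator ideal. This gives a coordinate vector $\va$ whose entries are small integers of $K$ and generate $K$ over $k$. Some combination $\xi$ of the entries with bounded integer coefficients generates $K$ over $k$. Its discriminant $\beta_1\in\OO_k$ is small and nonzero, and primes not dividing $\beta_1$ are unramified in $K$.

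Let $\sigma_1,\ldots,\sigma_e$ be the $k$-embeddings of $K$. A complex form $F$ of degree $m$ vanishes to order at least $t$ on $Z(P)$ if and only if
\begin{equation*}
\sum_{i=1}^e\sigma_i(\xi)^j(\partial^\alpha F)(\sigma_i\va)=0\qquad(0\leq j<e,\ |\alpha|<t).
\end{equation*}
This is a linear system of bounded size with small coefficients in $\OO_k$. By Cramer's rule its solution space has a basis of forms with small coefficients in $\OO_k$.

These forms have finitely many common zeros, and hence so do $r$ general linear combinations $F_1,\ldots,F_r$ of them. A general form $F_0$ of degree $m$ avoids those zeros. So the resultant of $F_0,\ldots,F_r$ is a nonzero polynomial of bounded degree in the coefficients of $F_0$ and of the linear combinations. We specialize these coefficients to bounded integers so that the resultant $\beta_2\in\OO_k$ stays nonzero. Then $\beta_2$ is small. If $\ip\nmid\beta_2$ then the common zero set of $F_1,\ldots,F_r$ modulo $\ip$ misses the hypersurface $F_0=0$, so it is finite. We take $\beta=\beta_1\beta_2$.
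\end{proof}

Put $Y=X^{d(\tau+2\varepsilon)}$, $c_r=1+1/r$, and $c_s=1/s-1/(s+1)$ for $1\leq s<r$. The $c_s$ are distinct and positive, and
\begin{equation}\label{weights}
\sum_{j=s}^rc_j=\frac{s+1}{s},\qquad\sum_{s=1}^rsc_s=\kappa(r).
\end{equation}
By Lemma \ref{goodprimes} there is a constant $J$ such that, for each $P$ and $s$, fewer than $J$ primes of norm at least $Y^{c_s}$ fail to be good for $P$. By the prime ideal theorem we can select, for each $s$, a set of $J$ primes with norms in $[Y^{c_s},2Y^{c_s}]$. After splitting $\cP$ into $J^r$ subsets, we may therefore assume that there are distinct primes $\ip_1,\ldots,\ip_r$, good for all $P\in\cP$, with
\begin{equation}\label{primesizes}
Y^{c_s}\leq\Norm\ip_s\leq 2Y^{c_s}.
\end{equation}

The \emph{type} of $P$ at $\ip$ is the reduction of the set $Z(P)$ modulo a prime of $\Qbar$ above $\ip$. It is a Frobenius-stable subset of $\IP^r(\overline{\IF}_\ip)$ with at most $e$ elements. Since $Z(P)$ is Galois-stable, the type does not depend on the prime chosen.

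Let $W\subseteq\IP^r_k$ be an integral closed subscheme of dimension $s\geq 1$ and degree at most $b$. Put $\rho=m^s\deg W$, and let $h(\ell)$ be the dimension of the space of forms of degree $m\ell$ modulo the ideal of $W$. Chardin's bound \cite{Chardin} for the Hilbert function of a reduced equidimensional variety gives
\begin{equation}\label{Hilbert}
h(\ell)\leq\deg W\binom{m\ell+s}{s}\leq\rho\binom{\ell+s}{s}.
\end{equation}
For a prime $\ip$, let $\OO$ be the localization of $\OO_k$ at $\ip$, with uniformizer $\pi$. Let $R_\ell$ be the image, in the homogeneous coordinate ring of $W$, of the forms of degree $m\ell$ over $\OO$. It is a free $\OO$-module of rank $h(\ell)$, and $R=\bigoplus_\ell R_\ell$ is a domain generated by $R_1$. The scheme $W_\ip=\operatorname{Proj}(R/\pi R)$ is the special fibre of the closure of $W$ in $\IP^r_\OO$. It has pure dimension $s$, and its degree in $\IP^r$ is $\deg W$.

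\begin{lemma}\label{basis}
Let $0<\eta<1$, and let $\ell$ be sufficiently large in terms of $r$, $m$, $b$ and $\eta$. Suppose that $\ip$ is good for $P_0\in\cP$ and that $\Norm\ip>m^rb$. Then $R_\ell$ has an $\OO$-basis represented by forms over $\OO$ that vanish on $Z(P_0)$ to orders at least $t_1,\ldots,t_{h(\ell)}$ respectively, where
\begin{equation*}
\sum_it_i\geq(1-\eta)\frac{s}{s+1}\,t\ell h(\ell).
\end{equation*}
\end{lemma}
\begin{proof}
Let $F_1,\ldots,F_r$ be the forms in the definition of a good prime. We successively choose $\OO$-linear combinations $G_1,\ldots,G_s$ of them such that $W_\ip\cap\{G_1=\cdots=G_i=0\}$ has pure dimension $s-i$. At each step there are at most $\rho$ components, by B\'ezout's theorem, and they have positive dimension. The combinations vanishing on a given component thus form a proper subspace of $\IF_\ip^r$. As $\Norm\ip>\rho$, these subspaces do not cover $\IF_\ip^r$, and the choice is possible. In the same way we find a form $G_0$ of degree $m$ over $\OO$ that vanishes at none of the remaining points.

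Now $G_0,\ldots,G_s$ have no common zero on $W_\ip$. By Nakayama's lemma $R_j=\sum_iG_iR_{j-1}$ for all large $j$, so $R$ is a finite module over its subring $B=\OO[G_0,\ldots,G_s]$. Since $R\otimes k$ has dimension $s+1$, the ring $B$ is a polynomial ring. Comparing Hilbert polynomials shows that $R$ has rank $\rho$ over $B$.

As $B$ is integrally closed, each element of $R$ satisfies a monic equation of degree at most $\rho$ over $B$. We apply this to the monomials of degree $m$, which generate $R$ as an algebra. It follows that the $B$-module $R$ is generated by homogeneous elements of degree at most $b_0=m^rb\binom{m+r}{r}$.

The localization of $R$ at the prime $\pi B$ is finite and torsion-free over a discrete valuation ring, hence free of rank $\rho$. So among our generators there are $g_1,\ldots,g_\rho$ whose images in $R/\pi R$ are linearly independent over the polynomial ring $B/\pi B$. The elements
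\begin{equation*}
g_iG_0^{a_0}\cdots G_s^{a_s}\qquad(1\leq i\leq\rho,\quad a_0+\cdots+a_s=\ell-\deg g_i)
\end{equation*}
of $R_\ell$ are then linearly independent modulo $\pi$, and extend to an $\OO$-basis. Each is represented by a form vanishing to order at least $t(a_1+\cdots+a_s)$ on $Z(P_0)$. To the other basis elements we assign the order $0$. By symmetry in $a_0,\ldots,a_s$, for $\ell\geq b_0$ the sum of the orders is
\begin{equation*}
\frac{ts}{s+1}\sum_{i=1}^\rho(\ell-\deg g_i)\binom{\ell-\deg g_i+s}{s}\geq\frac{ts}{s+1}\,\rho(\ell-b_0)\binom{\ell-b_0+s}{s}.
\end{equation*}
The lemma now follows from (\ref{Hilbert}).
\end{proof}

\begin{lemma}\label{auxiliary}
Let $X$ be sufficiently large in terms of $b$ and the fixed parameters. Let $\cQ\subseteq\cP$ be a set of points on $W$ that all have the same type at $\ip_j$, for each $j=s,\ldots,r$. Then there is a form over $k$ of degree $O_b(1)$ that vanishes on $\cQ$ but not on $W$.
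\end{lemma}
\begin{proof}
We may assume that $\cQ$ contains a point $P_0$. Fix $\eta>0$ with $(1-\eta)(\tau+2\varepsilon)>\tau+\varepsilon$, fix $\ell$ as in Lemma \ref{basis}, and write $h=h(\ell)$. Choose monomials $M_1,\ldots,M_h$ of degree $m\ell$ that are linearly independent on $W$. Suppose that no nontrivial $k$-linear combination of them vanishes on $\cQ$. The union of the sets $Z(P)$, $P\in\cQ$, is Galois-stable, so no nontrivial $\Qbar$-linear combination vanishes on it. Hence it contains points $z_1,\ldots,z_h$ with
\begin{equation*}
\Delta=\det(M_i(z_l))_{i,l}\neq 0.
\end{equation*}
Here we use coordinate vectors in the compositum $L$ of all conjugates over $k$ of the fields $k(P)$, $P\in\cQ$. For a place $w$ of $L$ the quotient
\begin{equation*}
\Delta_w=|\Delta|_w\prod_l|z_l|_w^{-m\ell}
\end{equation*}
does not depend on the choice of coordinate vectors. It is at most $h!$ if $w$ is Archimedean, and at most $1$ otherwise.

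Let $w$ lie above $\ip=\ip_j$, where $j\geq s$. As $\ip$ is unramified in $L$, the element $\pi$ is a uniformizer at $w$. Scale the $z_l$ so that $|z_l|_w=1$. Because the types agree, each $z_l$ is congruent modulo $\pi$ to a coordinate vector of a point of $Z(P_0)$. By Taylor expansion, the $i$-th basis form of Lemma \ref{basis} takes a value divisible by $\pi^{t_i}$ at each $z_l$. On $W$ the monomials $M_i$ are $\OO$-linear combinations of these basis forms. Therefore
\begin{equation*}
\Delta_w\leq|\pi|_w^{A},\qquad A=(1-\eta)\frac{s}{s+1}\,t\ell h.
\end{equation*}
By (\ref{weights}) and (\ref{primesizes}) we have $\prod_{j\geq s}\Norm\ip_j\geq Y^{(s+1)/s}$. The product formula for $\Delta$ gives
\begin{equation*}
1\leq h!\,X^{m\ell h}\prod_{j=s}^r\Norm\ip_j^{-A/d}\leq h!\,X^{\ell h(m-t(1-\eta)(\tau+2\varepsilon))}.
\end{equation*}
By (\ref{mt}) the last exponent is negative, and $h=O_b(1)$ by (\ref{Hilbert}). For large $X$ this is a contradiction.
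\end{proof}

We now count the types at $\ip$ of points on $W$. Over the extension of $\IF_\ip$ of degree $f$, the scheme $W_\ip$ has $O_b(\Norm\ip^{fs})$ points. A type is a union of Frobenius orbits on $W_\ip$ whose lengths add up to at most $e$. So there are $O_b(\Norm\ip^{es})$ types.

We claim that, for $s=r,r-1,\ldots,0$, the set $\cP$ is a union of $O(\prod_{j>s}\Norm\ip_j^{ej})$ subsets with two properties: each subset lies on an integral closed subscheme $W\subseteq\IP^r_k$ of dimension $s$ and degree $O(1)$, and on each subset the types at $\ip_{s+1},\ldots,\ip_r$ are constant. For $s=r$ we take $W=\IP^r$. To pass from $s$ to $s-1$ we split each subset according to the type at $\ip_s$, which produces $O(\Norm\ip_s^{es})$ parts. By Lemma \ref{auxiliary} and B\'ezout's theorem each part is covered by $O(1)$ integral subschemes of dimension $s-1$ and degree $O(1)$. This proves the claim.

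For $s=0$ each subset has $O(1)$ elements. With (\ref{weights}) and (\ref{primesizes}) we obtain
\begin{equation*}
|\cP|\ll\prod_{s=1}^r\Norm\ip_s^{es}\ll Y^{e\kappa(r)}=X^{de(\tau+2\varepsilon)\kappa(r)}.
\end{equation*}
Since $\varepsilon>0$ was arbitrary, Theorem \ref{Thmupper} is proved.

\section{Preliminaries on ideal lattices}\label{seclattices}
In this section and the next, $K$ is a number field of degree $D\geq 2$ and $0<\varepsilon<1$. No implied constant depends on $K$ except through $D$. In this section they depend only on $D$ and $\varepsilon$.

Let $K$ have $r_1$ real and $r_2$ complex places, and put $q=r_1+r_2-1$. As usual, $h_K$, $R_K$, $w_K$, $\Delta_K$ and $\zeta_K$ are its class number, regulator, number of roots of unity, discriminant and zeta function. We equip $K_\infty=K\otimes\R=\prod_{w\mid\infty}K_w\cong\R^D$ with Lebesgue measure and the norm $|v|=\max_w|v_w|$.

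An \emph{ideal lattice} is a lattice $\Lambda=u\ia\subset K_\infty$, where $\ia$ is a nonzero fractional ideal and $u=(u_w)$ has positive real components with $\prod_wu_w^{d_w}=\Norm\ia^{-1}$. Its determinant is $2^{-r_2}|\Delta_K|^{1/2}$. For a nonzero vector $\va$ with entries in $\ia$, let $[\va]$ be the projective point and $(\va)$ the ideal generated by the entries. Then
\begin{equation}\label{heightlattice}
\prod_{w\mid\infty}|u\va|_w^{d_w}=H([\va])^D\,\Norm\ib,\qquad\ib=(\va)\ia^{-1}\subseteq\OO_K.
\end{equation}
Let $\lambda_1\leq\cdots\leq\lambda_D$ be the successive minima of $\Lambda$ for the norm $|\cdot|$. Taking a single entry in (\ref{heightlattice}) shows that $\lambda_1\geq 1$, and Minkowski's second theorem gives $\lambda_1\cdots\lambda_D\asymp\det\Lambda$. We define
\begin{equation*}
\delta(K):=\inf_\Lambda\lambda_D(\Lambda)\geq 1,
\end{equation*}
where $\Lambda$ runs over all ideal lattices of $K$.

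The next lemma is an arithmetic form of Clifford's theorem (compare \cite{Groenewegen}). The argument with the trace form is a standard one.

\begin{lemma}\label{Clifford}
Every ideal lattice satisfies $\lambda_i\lambda_{D+1-i}\geq\delta(K)$ for $1\leq i\leq D$.
\end{lemma}
\begin{proof}
Choose $\Q$-linearly independent $a_1,\ldots,a_D\in\ia$ with $|ua_j|=\lambda_j$. The products $a_ja_l$ with $j\leq i$ and $l\leq D+1-i$ span $K$ over $\Q$. Otherwise there would be $c\in K^*$ with $\Tr_{K/\Q}(ca_ja_l)=0$ for all these $j$ and $l$, and two subspaces of dimensions $i$ and $D+1-i$ would be orthogonal for the trace form. Thus the ideal lattice $u^2\ia^2$ contains $D$ independent vectors of norm at most $\lambda_i\lambda_{D+1-i}$.
\end{proof}

We shall average over the Arakelov class group of $K$ (see \cite{GS}), which we parameterize as follows. Let $\Sigma\subset\R^{q+1}$ be the hyperplane of vectors with coordinate sum zero, with its Euclidean measure (of total mass $1$ if $q=0$). Let $F_K\subset\Sigma$ be a fundamental parallelepiped for the image of $\OO_K^*$ under $a\mapsto(d_w\log|a|_w)_w$. Its volume is $\sqrt{q+1}R_K$. Let $\cL$ be the set of pairs $(\ia,y)$, where $\ia$ runs over representatives of the ideal classes and $y\in F_K$. It carries the product of the counting measure and the measure on $\Sigma$. To $(\ia,y)$ we attach the ideal lattice
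\begin{equation*}
\Lambda=u\ia,\qquad u_w=\exp(y_w/d_w)\,\Norm\ia^{-1/D}.
\end{equation*}

\begin{lemma}\label{measure}
For $T\geq 1$, the subset of $\cL$ where $\lambda_1\leq T$ has measure $O(T^{D+\varepsilon})$. Consequently, for $A\geq 1$ and $j\geq 2$,
\begin{equation*}
\int_\cL\max\{\lambda_1,A\}^{-Dj}\ll A^{-D(j-1)+\varepsilon}.
\end{equation*}
\end{lemma}
\begin{proof}
Suppose that $|ua|\leq T$ for some nonzero $a\in\ia$. By (\ref{heightlattice}) the integral ideal $\ib=a\ia^{-1}$ has norm at most $T^D$, and $T^{-D}\leq|ua|_w\leq T$ for all $w\mid\infty$. The ideal $\ib$ determines $\ia$, and it determines $a$ up to a unit. For fixed $a$ the inequalities confine $y$ to a subset of $\Sigma$ of measure $O((\log 2T)^q)$, and multiplying $a$ by a unit translates this subset by a vector of the unit lattice. So each $\ib$ accounts for a subset of $\cL$ of measure $O((\log 2T)^q)$.

The number of ideals of a given norm is bounded by the $D$-fold divisor function. Hence there are $O(T^{D+\varepsilon/2})$ choices for $\ib$, and the first assertion follows. The second follows by splitting the range $\lambda_1>A$ dyadically.
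\end{proof}

\section{A uniform version of Schanuel's theorem}\label{secSchanuel}
Schanuel's constant is given by
\begin{equation}\label{Schanuelconstant}
S_K(n)=\frac{h_KR_K}{w_K\zeta_K(n+1)}\left(\frac{2^{r_1}(2\pi)^{r_2}}{\sqrt{|\Delta_K|}}\right)^{n+1}(n+1)^{q}.
\end{equation}
Let $n\geq 2$. We put
\begin{equation}\label{deferror}
\theta:=\frac{Dn}{2}-1-\varepsilon>0,\qquad\Err(X):=X^{D(n+1)-1}\min\{\delta(K),X\}^{-\theta}\quad(X>0).
\end{equation}
A polynomial in several blocks of variables is called multihomogeneous if it is homogeneous in each block.

\begin{proposition}\label{uniform}
The following estimates hold for $X\geq 1$.
\begin{enumerate}[(i)]
\item $S_K(n)\ll\delta(K)^{-\theta-1}$.
\item $N(\IP^n(K),X)=S_K(n)X^{D(n+1)}+O(\Err(X))$.
\item Let $\sigma_1,\ldots,\sigma_e$ be distinct embeddings of $K$ in $\IC$, and let $\Phi$ be a nonzero multihomogeneous complex polynomial in $e$ blocks of $n+1$ variables. Then the number of $P\in\IP^n(K)$ with $H(P)\leq X$ and $\Phi(\sigma_1P,\ldots,\sigma_eP)=0$ is $O(\Err(X))$.
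\end{enumerate}
The implied constants depend only on $D$, $n$, $\varepsilon$ and, in (iii), on $\deg\Phi$.
\end{proposition}

We use Schanuel's homogeneously expanding sets, but we build them from a fixed cube in place of a fundamental domain for the units. Let $F\subset\Sigma$ be a cube of volume $1$ that depends only on $q$, and let $\vd=(d_w)_w$. For $Y>0$ let $S(Y)$ be the set of $\vx\in K_\infty^{n+1}$ with all $|\vx|_w\neq 0$ and
\begin{equation*}
(d_w\log|\vx|_w)_w\in F+\vd(-\infty,\log Y].
\end{equation*}
Then $S(Y)=YS(1)$, and there is $c_0=c_0(D)\geq 1$ such that $0<|\vx|\leq c_0Y$ on $S(Y)$. By \cite[Lemmas 3 and 4]{MV} (see also \cite[Lemma 7.1]{Widmer1}), the boundary of $S(1)$ is covered by finitely many Lipschitz images of a cube of dimension $D(n+1)-1$, and
\begin{equation*}
\Vol S(1)=(n+1)^q(q+1)^{-1/2}(2^{r_1}\pi^{r_2})^{n+1}.
\end{equation*}
The Lipschitz data are $O(1)$, because $S(1)$ depends only on $r_1$, $r_2$ and $n$. Comparing with (\ref{Schanuelconstant}) we find
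\begin{equation}\label{mainterm}
\int_\cL\frac{\Vol S(1)}{(\det\Lambda)^{n+1}}=w_K\zeta_K(n+1)S_K(n).
\end{equation}
Lemma \ref{Clifford} gives $\det\Lambda\gg\max\{\lambda_1,\delta(K)^{1/2}\}^D$. So part \emph{(i)} of the proposition follows from (\ref{mainterm}) and Lemma \ref{measure}.

For $\cA\subseteq\IP^n(K)$ we define
\begin{equation*}
M(\cA,Y):=\int_\cL\big|\{\va\in\ia^{n+1}\setminus\{0\}:[\va]\in\cA,\ u\va\in S(Y)\}\big|.
\end{equation*}

\begin{lemma}\label{unfolding}
With $\ib$ running over the nonzero ideals of $\OO_K$, we have
\begin{equation*}
M(\cA,Y)=w_K\sum_\ib N(\cA,Y\Norm\ib^{-1/D}).
\end{equation*}
\end{lemma}
\begin{proof}
The map $(\ia,\va)\mapsto([\va],(\va)\ia^{-1})$ induces a bijection from the pairs $(\ia,\va)$ with $[\va]\in\cA$, taken modulo $\OO_K^*$, to the pairs $(P,\ib)$ with $P\in\cA$. Let $l(\va)$ be the projection of $(d_w\log|\va|_w)_w$ to $\Sigma$ along $\vd$. By (\ref{heightlattice}), the condition $u\va\in S(Y)$ means that
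\begin{equation*}
H(P)^D\Norm\ib\leq Y^D\quad\text{and}\quad y+l(\va)\in F.
\end{equation*}
As $\va$ runs through an orbit of $\OO_K^*$, the sets $F_K+l(\va)$ cover $\Sigma$ exactly $w_K$ times. So each orbit satisfying the first condition contributes $w_K\Vol F=w_K$.
\end{proof}

For an ideal lattice $\Lambda$ and $Y\geq 1$ we put $\mu_i=\min\{\lambda_i,Y\}$ and
\begin{equation*}
E(\Lambda,Y):=\frac{\mu_D}{Y}\prod_{i=1}^D\left(\frac{Y}{\mu_i}\right)^{n+1}.
\end{equation*}
Let $\cA_\Phi$ be the set of $P\in\IP^n(K)$ with $\Phi(\sigma_1P,\ldots,\sigma_eP)=0$.

\begin{lemma}\label{latticecount}
For $Y\geq 1$ we have
\begin{equation*}
|\Lambda^{n+1}\cap S(Y)|=\frac{\Vol S(1)}{(\det\Lambda)^{n+1}}Y^{D(n+1)}+O(E(\Lambda,Y)).
\end{equation*}
Moreover, the number of points $u\va\in\Lambda^{n+1}\cap S(Y)$ with $[\va]\in\cA_\Phi$ is $O(E(\Lambda,Y))$.
\end{lemma}
\begin{proof}
We use \cite[Theorem 5.4]{Widmer1}, which concerns a lattice in $\R^m$ with successive minima $\lambda_i'$, and a bounded set whose boundary is covered by $M$ images of $[0,1]^{m-1}$ under maps with Lipschitz constant $L$. It states that the number of lattice points in the set differs from volume over determinant by
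\begin{equation*}
O_m\Big(M\max_{0\leq j<m}\frac{L^j}{\lambda_1'\cdots\lambda_j'}\Big).
\end{equation*}
Here $m=D(n+1)$, $M\ll 1$ and $L\ll Y$. Up to bounded factors, the $\lambda_j'$ are the $\lambda_i$, each repeated $n+1$ times. So the error is $\ll\prod_{j<m}\max\{1,Y/\lambda_j'\}\ll E(\Lambda,Y)$.

For the second assertion take a basis $b_1,\ldots,b_D$ of $\Lambda$ with $|b_i|\ll\lambda_i$ \cite[Chapter V, Lemma 8]{Cassels}. By Cramer's rule and Minkowski's second theorem, a lattice vector of norm at most $c_0Y$ has $i$-th coordinate $O(Y/\lambda_i)$. The coordinates of the points of $\Lambda^{n+1}\cap S(Y)$ therefore lie in a product of sets of cardinalities $\asymp Y/\mu_i$, each occurring $n+1$ times.

The $\sigma_i$ extend to $\R$-algebra homomorphisms $K_\infty\to\IC$, which are linearly independent over $\IC$. Hence $\Phi(\sigma_1\vx,\ldots,\sigma_e\vx)$ is a nonzero polynomial in the coordinates of $\vx\in K_\infty^{n+1}$. By multihomogeneity it vanishes at $u\va$ whenever $[\va]\in\cA_\Phi$. By the Schwartz--Zippel lemma it vanishes on a proportion $O(\mu_D/Y)$ of the product set.
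\end{proof}

\begin{lemma}\label{averaged}
For all $Y>0$ we have $M(\cA_\Phi,Y)\ll\Err(Y)$ and
\begin{equation*}
M(\IP^n(K),Y)=w_K\zeta_K(n+1)S_K(n)Y^{D(n+1)}+O(\Err(Y)).
\end{equation*}
\end{lemma}
\begin{proof}
If $Y<1$ then both integrals $M$ vanish, by Lemma \ref{unfolding}. In this case the main term is $\ll Y^{D(n+1)}\leq\Err(Y)$ by part \emph{(i)}, since $w_K\ll 1$ and $\zeta_K(n+1)\leq\zeta(2)^D$.

Let $Y\geq 1$ and put $\delta_Y=\min\{\delta(K),Y\}$. If $\lambda_1>c_0Y$ then $\Lambda^{n+1}\cap S(Y)$ is empty. By Lemma \ref{measure}, the contribution of these lattices to $Y^{D(n+1)}$ times the integral (\ref{mainterm}) is
\begin{equation*}
\ll Y^{D(n+1)}\int_\cL\max\{\lambda_1,Y\}^{-D(n+1)}\ll Y^{D+\varepsilon}\leq\Err(Y).
\end{equation*}

By Lemma \ref{latticecount} it remains to integrate $E(\Lambda,Y)$ over the lattices with $\lambda_1\leq c_0Y$. As all $\mu_i\geq 1$, Lemma \ref{Clifford} gives $\mu_i\mu_{D+1-i}\geq\delta_Y$. Also $\mu_i\geq\lambda_1/c_0$. Therefore
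\begin{equation*}
\mu_1\cdots\mu_{D-1}\geq\delta_Y^{D/2-1},\qquad\mu_1\cdots\mu_D\gg\max\{\lambda_1,\delta_Y^{1/2}\}^D,
\end{equation*}
and so
\begin{equation*}
E(\Lambda,Y)\ll Y^{D(n+1)-1}\,\delta_Y^{1-D/2}\max\{\lambda_1,\delta_Y^{1/2}\}^{-Dn}.
\end{equation*}
By Lemma \ref{measure} the integral of the right-hand side is $\ll Y^{D(n+1)-1}\delta_Y^{1-Dn/2+\varepsilon}=\Err(Y)$.
\end{proof}

Lemma \ref{unfolding} shows that $N(\cA_\Phi,X)\leq M(\cA_\Phi,X)$, so part \emph{(iii)} of Proposition \ref{uniform} follows. For part \emph{(ii)} we invert Lemma \ref{unfolding} with the M\"obius function $\mu_K$ of $K$, and get
\begin{equation*}
N(\IP^n(K),X)=\frac{1}{w_K}\sum_\ib\mu_K(\ib)M(\IP^n(K),X\Norm\ib^{-1/D}).
\end{equation*}
We insert Lemma \ref{averaged}. The main terms add up to $S_K(n)X^{D(n+1)}$. For $b\geq 1$ we have $\min\{\delta(K),X/b\}\geq\min\{\delta(K),X\}/b$, and $D(n+1)-1-\theta\geq 2D$. Hence $\Err(X/b)\leq b^{-2D}\Err(X)$, and the error terms add up to $O(\zeta_K(2)\Err(X))$. Since $\zeta_K(2)\leq\zeta(2)^D$, the proof of Proposition \ref{uniform} is complete.

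\section{The general theorem}\label{secgeneral}
Let $e\geq 2$, $r\geq 1$ and $\tau\geq 1$. We say that a subset $\cS$ of $\IP^n(k;e)$ is \emph{$(r,\tau)$-admissible} if it has the following two properties.
\begin{enumerate}[(a)]
\item There is a dense open subset $U$ of $\Sym^e\IP^n$ with $\IP^n(k;e)_U\subseteq\cS$.
\item For each $P\in\cS$ there is a complex $(r+1)\times(n+1)$ matrix $A$ that is defined and injective on $Z(P)$, as a rational map $\IP^n\dashrightarrow\IP^r$, and satisfies $\tau(AZ(P))\leq\tau$.
\end{enumerate}

\begin{theorem}\label{generalthm}
Let $\cS\subseteq\IP^n(k;e)$ be $(r,\tau)$-admissible, and suppose that
\begin{equation*}
n>2\tau\kappa(r)+1.
\end{equation*}
Then $S(k,e,n)$ converges and, for $X\geq 1$,
\begin{equation*}
\sum_{[K:k]=e}\left|N(\cS\cap\IP^n(K),X)-S_K(n)X^{de(n+1)}\right|\ll X^{de(n+1)-1}.
\end{equation*}
In particular, (\ref{formula}) holds. The implied constant depends only on $k$, $e$, $n$, $r$, $\tau$ and $U$.
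\end{theorem}

Because of the absolute values, the asymptotic formula persists when $k(P)$ and the sum defining $S(k,e,n)$ are restricted to any family of fields, such as those with a prescribed Galois group or prescribed local behaviour.

\section{Proof of Theorem \ref{generalthm}}\label{secproofgeneral}
Put $D=de\geq 2$. Choose a rational number $\tau'>\tau$ with $n>2\tau'\kappa(r)+1$. Then $Dn/2-1>D\tau'\kappa(r)$, so we can fix $0<\varepsilon<1$ such that the number $\theta$ in (\ref{deferror}) satisfies
\begin{equation}\label{thetalarge}
\theta>D\tau'\kappa(r)+\varepsilon.
\end{equation}
Throughout, $K$ is an extension of $k$ of degree $e$, with $k$-embeddings $\sigma_1,\ldots,\sigma_e$.

Fix a nonzero multihomogeneous polynomial $\Phi$ that vanishes on the diagonals of $(\IP^n)^e$ and on the preimage of the complement of $U$. If $P\in\IP^n(K)$ and $\Phi(\sigma_1P,\ldots,\sigma_eP)\neq 0$, then $k(P)=K$ and $P\in\cS$ by (a). Parts \emph{(ii)} and \emph{(iii)} of Proposition \ref{uniform} yield
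\begin{equation}\label{onefield}
N(\cS\cap\IP^n(K),X)=S_K(n)X^{D(n+1)}+O\big(X^{D(n+1)-1}\min\{\delta(K),X\}^{-\theta}\big),
\end{equation}
uniformly in $K$. In particular, $\cS$ is not empty. By (b), the open set $\Omega=\Omega_r(\tau')$ of Lemma \ref{open} is not empty either. We define
\begin{equation*}
\gamma(K):=\min\{H(Q):Q\in\IP^r(K),\ (\sigma_1Q,\ldots,\sigma_eQ)\in\Omega\}.
\end{equation*}
The proof of the next lemma shows that such points $Q$ exist.

\begin{lemma}\label{gammabounds}
There is a constant $c$, independent of $K$, such that $\gamma(K)\leq c\,\delta(K)$, and such that $\gamma(K)\leq cH(P)$ for all $P\in\cS\cap\IP^n(K)$.
\end{lemma}
\begin{proof}
Fix nonzero multihomogeneous polynomials $\Psi_1,\ldots,\Psi_l$, of positive degree in each block, that define the complement of $\Omega$. Then $e$ vectors in $\IC^{r+1}$ are all nonzero and represent a point of $\Omega$ if and only if some $\Psi_i$ does not vanish at them.

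Choose an ideal lattice $u\ia$ and a $\Q$-basis $a_1,\ldots,a_D\in\ia$ of $K$ with $|ua_j|\leq 2\delta(K)$. Let $\va$ be the vector with entries $\sum_jc_{ij}a_j$, $0\leq i\leq r$. The matrix $(\sigma_ia_j)$ has rank $e$, so $\Psi_1(\sigma_1\va,\ldots,\sigma_e\va)$ is a nonzero polynomial in the $c_{ij}$. It is nonzero for some integers $0\leq c_{ij}\leq\deg\Psi_1$. Then (\ref{heightlattice}) gives $\gamma(K)\leq H([\va])\ll\delta(K)$.

Next let $\va\in K^{n+1}$ represent a point $P\in\cS$. By (b), for some $i$ the expression $\Psi_i(A\sigma_1\va,\ldots,A\sigma_e\va)$ is a nonzero polynomial in the entries of $A$. It is nonzero at some matrix $A$ with integer entries in $[0,\deg\Psi_i]$. Such a matrix commutes with the embeddings, so $\gamma(K)\leq H([A\va])\ll H(P)$.
\end{proof}

\begin{lemma}\label{convergence}
The series $\sum_K\gamma(K)^{-\theta}$ converges.
\end{lemma}
\begin{proof}
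A point $Q$ as in the definition of $\gamma(K)$ has $e$ distinct conjugates. So it determines $K=k(Q)$, and it satisfies $\tau(Z(Q))<\tau'$. By Theorem \ref{Thmupper} there are $O(T^{D\tau'\kappa(r)+\varepsilon})$ fields with $\gamma(K)\leq T$. Now sum dyadically and use (\ref{thetalarge}).
\end{proof}

Part \emph{(i)} of Proposition \ref{uniform} and Lemma \ref{gammabounds} give
\begin{equation}\label{constantbound}
S_K(n)\ll\gamma(K)^{-\theta-1},
\end{equation}
so $S(k,e,n)$ converges by Lemma \ref{convergence}. We claim that, for all $K$ and all $X\geq 1$,
\begin{equation}\label{final}
\left|N(\cS\cap\IP^n(K),X)-S_K(n)X^{D(n+1)}\right|\ll X^{D(n+1)-1}\gamma(K)^{-\theta}.
\end{equation}
If $\gamma(K)\leq cX$ then $\min\{\delta(K),X\}\geq\gamma(K)/c$, and (\ref{final}) follows from (\ref{onefield}). If $\gamma(K)>cX$ then $N(\cS\cap\IP^n(K),X)=0$ by Lemma \ref{gammabounds}, and (\ref{final}) follows from (\ref{constantbound}).

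Summing (\ref{final}) over $K$ by means of Lemma \ref{convergence} gives the estimate in Theorem \ref{generalthm}. Each point of $\cS$ lies in $\IP^n(K)$ for exactly one $K$, so (\ref{formula}) follows as well.

\section{Proofs of Theorems \ref{ThmManin}, \ref{Thmcurves} and \ref{Thmlinear}}\label{secdeduce}
In each case we check the hypotheses of Theorem \ref{generalthm}. Recall that a non-empty open subset of $(\IP^n)^e$ that is stable under permutations is the preimage of a dense open subset of $\Sym^e\IP^n$.

\begin{proof}[Proof of Theorem \ref{ThmManin}]
Since $\kappa(r)\leq r+1+\log r$, we have $n>4\kappa(r)+1$. Choose a rational $\tau>2$ with $n>2\tau\kappa(r)+1$. As $e\leq 2^r$, the open set $\Omega_r(\tau)$ is not empty by Lemma \ref{examples}, \emph{(i)}. Consider the tuples in $(\IP^n)^e$ whose projection to the first $r+1$ coordinates is defined and lies in $\Omega_r(\tau)$. They form the preimage of a dense open subset $U$ of $\Sym^e\IP^n$, defined over $\Q$. For every dense open $U'\subseteq U$ the set $\IP^n(k;e)_{U'}$ is $(r,\tau)$-admissible, and Theorem \ref{generalthm} applies.
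\end{proof}

\begin{proof}[Proof of Theorem \ref{Thmcurves}]
Put $r=\lceil\log e/\log\tau\rceil$, so that $e\leq\tau^r\leq 2^{\tau r}\leq 2^n$. For rational $\tau_0\in(2,\tau]$ the set $\Omega_n(\tau_0)$ is open and not empty, by Lemmata \ref{examples} and \ref{open}. This gives (a). Proposition \ref{projection} now shows that $\cS$ is $(2r-1,\tau)$-admissible. Finally $\kappa(2r-1)\leq 3r-1$, and hence
\begin{equation*}
2\tau\kappa(2r-1)+1<6\tau r\leq n.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thmlinear}]
A point $P$ belongs to $\cS$ if and only if $Z(P)$ spans $\IP^n$. As $e>n$, this condition defines a dense open subset of $\Sym^e\IP^n$, and (a) holds. Suppose that $n\geq 10\sqrt e+1$. By Lemma \ref{examples}, \emph{(ii)}, every $P\in\cS$ satisfies $\tau(Z(P))\leq 2e/(n+1)\leq\sqrt e$. Proposition \ref{projection} with $r=2$ shows that $\cS$ is $(3,\sqrt e)$-admissible. Since $\kappa(3)=29/6$, we have $2\sqrt e\,\kappa(3)+1<n$, and the first assertion follows from Theorem \ref{generalthm}.

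Now suppose that $n(n+1)\leq e$. If $\alpha$ has degree $e$ over $k$, then the point $(1:\alpha:\cdots:\alpha^n)$ lies in $\cS$ and has height $H(\alpha)^n$. By Masser and Vaaler \cite{MV}, the number of such $\alpha$ with $H(\alpha)\leq T$ is asymptotic to a positive constant times $T^{de(e+1)}$. Hence $N(\cS,X)\gg X^{de(e+1)/n}$ for large $X$. As $(e+1)/n>n+1$, this proves the second assertion.
\end{proof}

\end{document}
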